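\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cM}{\mathcal M}
\newcommand{\z}{\mathfrak z}
\newcommand{\osc}{\operatorname{osc}}

\title[Multi-level pinning for random surfaces]{Multi-level pinning for random surfaces: first-order wetting and the prewetting line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
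We study a random surface over $\bbZ^d$, $d\ge2$, above a hard wall that rewards contacts and also acts at a distance. We prove that a repulsive tail decaying like an inverse power of the height, however weak, makes the wetting transition first order. We also prove that a line of transitions between a thin and a thick film, the prewetting line, issues from the wetting point. For a tail $Ah^{-p}$ and a small pressure $\lambda$, the thick film has height $(pA/\lambda)^{1/(p+1)}$ to leading order, and the line reaches the wetting point with exponent $p/(p+1)$. An attractive tail prevents wetting, and the film unbinds with mean-field exponents when its amplitude vanishes. These results hold at every temperature for the Solid-on-Solid and discrete Gaussian models, and for all uniformly convex real-valued gradient fields. For the two-dimensional free field, first-order wetting and prewetting persist for exponential tails $e^{-\gamma h}$ with $\gamma<\sqrt{8\pi}$.
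\end{abstract}

\maketitle

\section{Introduction and motivations}

Take a random surface $\phi:\bbZ^d\to[0,\infty)$ above a hard wall, and give it a reward $\e$ at each site where it is close to the wall. If $\e$ exceeds a threshold $\e_w$ the surface is bound to the wall, and below the threshold it moves off to infinity. We refer to \cite{Vel06} for a survey of this wetting transition. A real substrate also acts at a distance, so that the surface feels a potential $\sum_xU(\phi_x)$ involving all heights. For $d=1$ such multi-level problems were studied by Caputo, Martinelli and Toninelli \cite{CMT}. They showed that a walk with rewards $\e_j\ge0$ at the levels $j$ stays unbound as long as $\sum_j(j+1)\e_j$ is small. The borderline decay on the line is thus $h^{-2}$. At this decay a sufficiently strong repulsive tail makes the transition first order \cite{CDH}.

The case of physical interest is $d=2$, with the van der Waals tail $U(h)\sim Ah^{-2}$. The expected picture goes back to Cahn \cite{Cahn} and to Ebner and Saam \cite{ES}; see \cite{Die,BR} for reviews. If the tail is repulsive, the thickness of the film should jump from a finite value to infinity at $\e_w$. When a pressure $\lambda$ pushes the surface towards the wall, the jump should survive as a transition between a thin and a thick film, along the \emph{prewetting line}. The thick film should have height of order $\lambda^{-1/3}$, and the line should reach the wetting point tangentially, with exponent $2/3$ \cite{HS}. An attractive tail should instead prevent wetting. Prewetting has been observed, for instance for helium on cesium \cite{RT}. The mathematical analysis of wetting with a long-range wall is Open Problem 12 in \cite{Vel06}.

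In this paper we prove these predictions for the standard effective interface models, in all dimensions $d\ge2$ and for all power-law tails. No parameter has to be large. In particular the amplitude of the tail can be arbitrarily small, so that, unlike on the line, no repulsive power law is a negligible perturbation of the contact potential. For the two-dimensional free field we also treat exponential tails, up to the decay rate at which the renormalization group \cite{BHL,FH} predicts that they become irrelevant.

To our knowledge, neither first-order wetting nor a prewetting line had been established for a gradient surface in dimension $d\ge2$. The earlier results we know of concern contact potentials. For the free field $\e_w>0$ when $d=2$ \cite{CV}, while for $d\ge3$ one has $\e_w=0$ \cite{BDZ,CoM} and the transition has infinite order \cite{GL}. For the Solid-on-Solid model at low temperature the contact density also vanishes continuously at $\e_w$ \cite{Lac}. That model has first-order layering transitions \cite{DM,CM}, but they occur between consecutive integer levels and rely on the rigidity of the surface. The transition found here has a jump that diverges as $\lambda\to0$, and it is present for rough surfaces too.

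Our framework is that of chessboard estimates \cite{FILS,Bis}. They were used to prove coexistence between different wells of a potential in \cite{DoS,KS}, and to study the localized phase of the wetting model in \cite{Vel09}. We deduce a transition from a gap in the possible values of a density, in the spirit of \cite{KS,BK}. Such arguments usually need a large parameter that makes both phases explicit. Here nothing is known about the thin phase, and even the location of $\e_w$ is unknown.

We use the \emph{height} as the large parameter, and show that the surface hardly ever crosses a high level $t$. Divide space into cubes of side $r$, with $r^dU(t)\gg1$. A cube in which the surface stays close to $t$ has a large potential energy. The difficulty lies in the cubes where the surface goes from $t$ down to the wall, because they may collect a reward of order $r^d$. A deterministic lemma shows that any such cube contains a dyadic sub-cube in which the surface oscillates strongly, and which either has unit side or contains no contact. When that sub-cube is reflected throughout the torus, the reward is bounded or absent, and the cost can be computed for the free surface. A Peierls argument then forbids the level $t$. This is done in Section \ref{sec:forb}. In Section \ref{sec:phase} the phase diagram is derived from the forbidden levels and from convexity. The estimates on the free surface are in the appendix.

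\section{Models and results}

\subsection{Surfaces and wall potentials}
Let $d\ge2$. Heights take values in $\bbS=\bbR$ or $\bbS=\bbZ$, equipped with the Lebesgue or the counting measure. Intervals of heights are understood to be intersected with $\bbS$.

\begin{definition}\label{def:V}
The interaction $V$ is one of the following, with $\beta>0$ arbitrary:
\begin{enumerate}[1)]
\item $\bbS=\bbR$, and $V$ is even and $C^2$, with $V(0)=0$ and $0<\inf V''\le\sup V''<\infty$. The case $V(h)=h^2/2$ is the free field;
\item $\bbS=\bbZ$ or $\bbR$, and $V(h)=\beta|h|$ (Solid-on-Solid);
\item $\bbS=\bbZ$ and $V(h)=\beta h^2$ (discrete Gaussian).
\end{enumerate}
\end{definition}

Fix $a>0$, a real $\sigma\ne0$, and a continuous function $W:[0,\infty)\to(0,\infty)$ that vanishes at infinity. For $\e\ge0$ and $\lambda\in[0,1]$ the wall potential is
\[
U(h)=W(h)-\e\,\mathbf 1(h\le a)+\lambda P(h),\qquad P(h)=\frac{(1+h)^\sigma}{\sigma}.
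\]
A site with $\phi_x\le a$ is called a \emph{contact}. The function $W$ is the repulsive tail. If $\sigma=1$ then $\lambda$ is a pressure, and if $\sigma<0$ it is the amplitude of an attractive tail. For integer heights, this is the potential of \cite{CMT} with the signed rewards $\e_j=-U(j)$.

Let $\bbT_L=(\bbZ/L\bbZ)^d$, where $L\ge4$ is always a power of two. For an integer $H\ge a$ set
\[
Z_{L,H}=\int_{[0,H]^{\bbT_L}}\exp\Big(-\sum_eV(\nabla_e\phi)-\sum_xU(\phi_x)\Big)\,d\phi,
\]
where $e$ runs over the edges, each with a fixed orientation. Let $\mu_{L,H}$ be the associated probability measure. The free energy is
\begin{equation}\label{eq:f}
f(\e,\lambda)=\lim_{H\to\infty}f_H(\e,\lambda),\qquad f_H(\e,\lambda)=\lim_{L\to\infty}L^{-d}\log Z_{L,H}-\kappa,
\end{equation}
where the constant $\kappa$ is chosen so that $f=0$ when $U\equiv0$. Both limits are monotone; see Lemma \ref{lem:free}. For fixed $H$ the heights are bounded, so $f_H$ does not depend on the choice of periodic boundary conditions. The function $f$ is convex, and its one-sided derivatives $\partial_\e^\pm f$ are contact densities.

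We write $\cM(\e,\lambda)$ for the set of limit points of $\mu_{L,H}$ on $[0,\infty]^{\bbZ^d}$, as first $L\to\infty$ and then $H\to\infty$. Those that are supported on finite heights are translation invariant Gibbs measures. The same is true of their limits as $\e$ varies, because the finite-volume kernels are continuous in $\e$ and in the boundary condition.

\subsection{Wetting and prewetting}
We work under one of two assumptions.
\begin{enumerate}[(A)]
\item $W(h)\ge c(1+h)^{-p}$ for some $c,p>0$.
\item The model is the free field in $d=2$, and $W(h)\ge ce^{-\gamma h}$ for some $c>0$ and $0<\gamma<\sqrt{8\pi}$.
\end{enumerate}

\begin{maintheorem}[First-order wetting]\label{th1}
Assume (A) or (B). There exist $\e_w,\rho_0,C\in(0,\infty)$ such that the following holds.
\begin{enumerate}[i)]
\item $f(\e,0)=0$ for $\e\le\e_w$, and $f(\e,0)\ge\rho_0(\e-\e_w)$ for $\e\ge\e_w$.
\item If $\e<\e_w$, every $\nu\in\cM(\e,0)$ is concentrated on $\phi\equiv\infty$.
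\item If $\e>\e_w$, every $\nu\in\cM(\e,0)$ satisfies
\[
\nu(\phi_0\le a)\ge\rho_0,\qquad \nu(\phi_0>t)\le Ce^{-\sqrt t}\quad\text{for all }t\ge0.
\]
At $\e=\e_w$ there is a translation invariant Gibbs measure with the same bounds.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}[Prewetting line]\label{th2}
Assume (A) or (B). There exist $\lambda_0>0$ and a continuous function $\e_*:[0,\lambda_0]\to(0,\infty)$, with $\e_*(0)=\e_w$, such that
\[
\partial_\e^-f(\e_*(\lambda),\lambda)\le\rho_0/4,\qquad \partial_\e^+f(\e_*(\lambda),\lambda)\ge\rho_0 .
\]
Moreover, the left derivative tends to $0$ as $\lambda\to0$.
\end{maintheorem}

\begin{remark}
The wetting parameter of \cite{BHL,FH} equals $\gamma^2/4\pi$ in our normalization. Those papers predict that an exponential tail dominates the hard wall exactly when this parameter is less than $2$. We therefore expect the range of $\gamma$ in (B) to be optimal for weak tails, but we do not prove this. Nor do we study the critical point at which the prewetting line is expected to end.
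\end{remark}

\subsection{Power-law tails}
Suppose now that
\begin{equation}\label{eq:power}
\lim_{h\to\infty}h^pW(h)=A\in(0,\infty),\qquad p>0,\quad \sigma>-p .
\end{equation}
For $\lambda>0$, the minimizer and the minimum of $Ah^{-p}+\lambda h^\sigma/\sigma$ are
\[
\ell=\Big(\frac{pA}{\lambda}\Big)^{1/(p+\sigma)},\qquad u=A\Big(1+\frac p\sigma\Big)\ell^{-p}.
\]

\begin{maintheorem}[Thin and thick films]\label{th3}
Assume \eqref{eq:power}. There is a constant $C$ such that the following holds for all small $\lambda>0$.
\begin{enumerate}[i)]
\item If $\e>\e_*(\lambda)$, every $\nu\in\cM(\e,\lambda)$ satisfies $\nu(\phi_0>t)\le Ce^{-\sqrt t/2}$ for all $t\ge0$.
\item As $\lambda\to0$, uniformly in $0\le\e<\e_*(\lambda)$ and $\nu\in\cM(\e,\lambda)$,
\[
\phi_0/\ell\to1\ \text{ in $\nu$-probability},\qquad f(\e,\lambda)=-u\,(1+o(1)).
\]
\item At $\e=\e_*(\lambda)$ there are two distinct translation invariant Gibbs measures, a thin one as in i) and a thick one as in ii).
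\item If $\sigma>0$, there is a constant $\rho_*\in[\rho_0,1]$ such that, as $\lambda\to0$,
\[
\e_w-\e_*(\lambda)=\frac{u}{\rho_*}\,(1+o(1)).
\]
\end{enumerate}
\end{maintheorem}

The constant $\rho_*$ is defined in Section \ref{sec:th3}. It plays the role of the contact density of the thin film at the wetting point, so that iv) is the Clausius--Clapeyron law of \cite{HS}. We spell out the two cases that occur with van der Waals forces.

\begin{maincorollary}\label{cor1}
\begin{enumerate}[i)]
\item Let $p=2$ and $\sigma=1$. As $\lambda\to0$, the thick film has height $(2A/\lambda)^{1/3}(1+o(1))$, and
\[
\e_w-\e_*(\lambda)\sim3\rho_*^{-1}(A\lambda^2/4)^{1/3}.
\]
\item Let $p=3$, $\sigma=-2$ and $\e<\e_w$. As $\lambda\to0$, the film unbinds continuously. Its height is $(3A/\lambda)(1+o(1))$, and $f(\e,\lambda)\sim\lambda^3/(54A^2)$.
\end{enumerate}
\end{maincorollary}

The exponents in ii) are those predicted for long-range critical wetting in \cite{DS}.

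\begin{remark}
An attractive tail suppresses wetting altogether. Indeed, if $U(h)\le-ch^{-q}$ for some $c,q>0$ and all large $h$, then \eqref{eq:fbounds} below with $w=h$ large gives $f>0$, whatever the potential is near the wall.
\end{remark}

\section{Forbidden heights}\label{sec:forb}

Constants $c,C>0$ may change from line to line. They may depend on $d,V,a,W,\sigma$, but never on $\e,\lambda,L,H$. We often write $\mu$ for $\mu_{L,H}$.

\begin{definition}
Given $\e,\lambda,H$, a level $t>a$ is \emph{forbidden} if
\begin{equation}\label{eq:forb}
\limsup_{L\to\infty}\ \max_{x,y\in\bbT_L}\ \mu_{L,H}(\phi_x\le t+1,\ \phi_y\ge t)\le e^{-\sqrt t}.
\end{equation}
\end{definition}

\subsection{Comparison with the free surface}
Let $\bP_L$ be the law on $\bbS^{\bbT_L}$ with $\phi_0=0$ and weight $\exp(-\sum_eV(\nabla_e\phi))$, and let $Z_L^{\rm free}$ be its normalization. For $r\le L/2$ a power of two, an \emph{$r$-cube} is a set $rz+\{0,\dots,r\}^d$ with $z\in\bbZ^d$. There are $(L/r)^d$ of them in the torus, and adjacent ones share a face. We write $\osc_Q\phi=\max_Q\phi-\min_Q\phi$. The next lemma is proved in the appendix.

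\begin{lemma}\label{lem:free}
(a) For all $s>0$,
\[
\bP_L\big(\osc_Q\phi>s\text{ for every $r$-cube }Q\big)\le\big((2r)^Ce^{-cs}\big)^{(L/r)^d}.
\]
(b) The limits in \eqref{eq:f} exist and are finite, and
\[
Z_{L,H}\ge e^{L^d(\kappa+f_H)},\qquad \limsup_{L\to\infty}L^{-d}\log Z_L^{\rm free}\le\kappa .
\]
(c) For all integers $h\ge0$ and $w\ge1$ with $h+w\le H$,
\begin{equation}\label{eq:fbounds}
-\sup_{[h,h+w]}U-Ce^{-cw}\le f_H\le-\inf U .
\end{equation}
\end{lemma}

We record some consequences. The function $f=\sup_Hf_H$ is convex and lower semicontinuous, hence continuous in $\lambda\in[0,1]$. It is nondecreasing and $1$-Lipschitz in $\e$, so it is jointly continuous. By \eqref{eq:fbounds}, $f(\e,0)\ge0$ and $f(0,0)=0$. Restricting all heights to $[0,a]$ gives $f_H\ge\e-C$. Since $P\ge-1/|\sigma|$, we obtain
\begin{equation}\label{eq:omega}
U+f_H\ge-C\ \text{ on }[0,\infty),\qquad U+f_H\ge W-\omega\ \text{ on }(a,\infty),
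\end{equation}
where $\omega=\lambda/|\sigma|+|f_H(0,\lambda)|$. This $\omega$ does not depend on $\e$. Its limit as $H\to\infty$ is a continuous function of $\lambda$ that vanishes at $\lambda=0$.

Let $\mathcal E$ be an event, and let $\Psi$ be a function of the gradients only, with values in $(-\infty,\infty]$. Suppose that $\sum_x(U(\phi_x)+f_H)\ge\Psi$ on $\mathcal E$. Integrating separately over $\phi_0\in[0,H]$ and over the gradients, and using Lemma \ref{lem:free}(b), we get
\begin{equation}\label{eq:compare}
\mu_{L,H}(\mathcal E)\le(H+1)\,Z_L^{\rm free}e^{-\kappa L^d}\,\bE_L\big[e^{-\Psi}\big]\le e^{o(L^d)}\,\bE_L\big[e^{-\Psi}\big].
\end{equation}

\subsection{Chessboard and Peierls estimates}
As a nearest neighbor Gibbs measure with even interaction, $\mu$ is reflection positive with respect to hyperplanes through sites. Let $E$ be an event depending on the heights in $\{0,\dots,r\}^d$. Successive reflections transport $E$ to an event $E_Q$ in each $r$-cube $Q$. Set
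\[
\z_r(E)=\mu\Big(\bigcap_QE_Q\Big)^{(r/L)^d}.
\]
The chessboard estimate and its standard corollary (see \cite{FILS} and \cite[Section 5]{Bis}) state that, for distinct $r$-cubes $Q_1,\dots,Q_k$ and events $E,E^1,\dots,E^m$ as above,
\begin{equation}\label{eq:chess}
\mu(E_{Q_1}\cap\dots\cap E_{Q_k})\le\z_r(E)^k,\qquad \z_r(E^1\cup\dots\cup E^m)\le\sum_i\z_r(E^i).
\end{equation}
If $E$ is the event that $F$ occurs in a given $r'$-cube contained in $\{0,\dots,r\}^d$, with $F$ invariant under the symmetries of that cube, then the first inequality at scale $r'$ gives
\begin{equation}\label{eq:nested}
\z_r(E)\le\z_{r'}(F).
\end{equation}

\begin{lemma}\label{lem:peierls}
Let $L\ge8r$. Suppose that each $r$-cube receives a random label $+$, $-$ or \emph{bad}, and that a $+$ cube never meets a $-$ cube. Suppose also that any $k$ given cubes are all bad with probability at most $\delta^k$. Then, for any cubes $Q$ and $Q'$, the probability that $Q$ is not $+$ and $Q'$ is not $-$ is at most $C\delta$.
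\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Join $Q$ to $Q'$ by a sequence of at most $d+1$ cubes, with consecutive ones in a common row parallel to an axis. Outside an event of probability $(d+1)\delta$ none of them is bad, and then two consecutive ones have opposite labels.

These two cubes lie in a two-dimensional layer of $N\times N$ cubes, with $N=L/r$. Cut the layer open into a square so that both cubes are at distance at least $N/4-1$ from its boundary. Every nearest neighbor path of cubes between them meets a bad cube. By planar duality there is a $*$-connected set of bad cubes that either surrounds one of the two, or meets both the segment between them and the boundary of the square. In both cases, if the set has $k$ elements, it comes within distance $Ck$ of one of the two cubes. The probability of this is at most $\sum_{k\ge1}Ck^2(C\delta)^k\le C\delta$.
\end{proof}

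\subsection{General interactions}
The following result requires no information on the behavior of the surface near the wall.

\begin{proposition}\label{prop:main}
There exists $t_0$ such that the following holds for all $t\ge t_0$ and all $\Delta\in[\exp(-t^{1/5}),1]$. Assume that
\[
U+f_H\ge-\Delta\ \text{ on }(a,\infty),\qquad U+f_H\ge\Delta\ \text{ on }[t-2t^{3/4},t+2t^{3/4}].
\]
Then $t$ is forbidden. If the second inequality holds on $[t-2t^{3/4},\infty)$, then also $\limsup_L\mu_{L,H}(\phi_0\ge t)\le e^{-\sqrt t}$.
\end{proposition}

Let $s>0$. For any power of two $r'$, we call an $r'$-cube \emph{steep} if the oscillation of $\phi$ in it exceeds $s$, and either $r'=1$ or the cube contains no contact.

\begin{lemma}\label{lem:chain}
Let $Q$ be a $2^k$-cube that contains a contact. If no $r'$-cube contained in $Q$ is steep, then $\max_Q\phi\le a+(k+1)s$.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. For $k\ge1$, the cube $Q$ is the union of $2^d$ cubes of side $2^{k-1}$, all of which contain its center. By induction, the heights are at most $a+ks$ in those that contain a contact. There is at least one such cube, so the center has height at most $a+ks$. In each of the other cubes the oscillation is at most $s$.
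\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Put $s=t^{3/4}$, and let $r$ be the power of two with
\[
t^{2/3}\le r^d\Delta<2^dt^{2/3}.
\]
For large $t$ we have $\log r\le t^{1/5}$, and hence $a+(1+\log_2r)s<t$. Label an $r$-cube $-$ if all its heights are smaller than $t$, label it $+$ if they are all larger than $t+1$, and call it bad otherwise.

Consider a bad cube with no steep sub-cube. Its maximum is at least $t$, so by Lemma \ref{lem:chain} it contains no contact. As it is not itself steep, its oscillation is at most $s$. Thus a bad cube either contains a steep sub-cube, or is \emph{flat}, meaning that all its heights lie in $[t-s,t+1+s]$.

If all $r$-cubes are flat, then $U(\phi_x)+f_H\ge\Delta$ at every site. By \eqref{eq:compare},
\[
\limsup_L\z_r(\text{flat})\le e^{-r^d\Delta}\le e^{-t^{2/3}}.
\]
If all $r'$-cubes are steep and $2\le r'\le r$, there is no contact in the whole torus, so $U(\phi_x)+f_H\ge-\Delta$ at every site. If $r'=1$, we use instead the first bound in \eqref{eq:omega}. In both cases we apply \eqref{eq:compare}, with $\Psi=\infty$ unless every $r'$-cube has oscillation larger than $s$. Lemma \ref{lem:free}(a) then gives
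\[
\limsup_L\z_{r'}(\text{steep})\le e^{C+r^d\Delta}(2r)^Ce^{-cs}\le\exp\big(Ct^{2/3}-ct^{3/4}\big).
\]
An $r$-cube has at most $2r^d$ sub-cubes of the above form. By \eqref{eq:chess} and \eqref{eq:nested},
\[
\limsup_L\z_r(\text{bad})\le2e^{-t^{2/3}}
\]
for large $t$. If $\phi_x\le t+1$ and $\phi_y\ge t$, then a cube containing $x$ is not $+$ and a cube containing $y$ is not $-$. Lemma \ref{lem:peierls} now yields \eqref{eq:forb} for large $t$.

Under the stronger assumption, \eqref{eq:compare} also gives $\limsup_L\z_r(+)\le e^{-t^{2/3}}$. If $\phi_0\ge t$, a cube containing the origin is either $+$ or bad. This proves the last claim.
\end{proof}

\subsection{Exponential tails for the free field}
For exponential tails the cubes must have exponential size, and Lemma \ref{lem:chain} is too crude. We replace it by Gaussian domination.

\begin{proposition}\label{prop:gff}
Assume (B). There exist $t_0$ and $C$ such that every $t\ge t_0$ with $\omega\le e^{-Ct}$ is forbidden.
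\end{proposition}

Set $g=1/2\pi$. For a square $B$, let $\phi^B$ be the harmonic extension of the values of $\phi$ on its boundary, and let $\zeta^B=\phi-\phi^B$ on $B$. We use the following known facts.
\begin{enumerate}[(F1)]
\item Under $\bP_L$, the fields $\zeta^B$ attached to squares with disjoint interiors are independent free fields with zero boundary condition. If $B$ has side $n$, the variance of $\zeta^B$ is at most $g\log n+C$ everywhere, and at least $g\log n-C$ at the center \cite[Chapter 4]{LL}.
\item For each $\eta>0$ there is an odd integer $K\ge5$ with the following property. A nonnegative harmonic function in a square of large side $n$ varies by a factor at most $1+\eta$ in the concentric square of side $3n/K$ \cite[Section 6.3]{LL}.
\item If $\xi=\sum_xb_x\phi_x$ with $\sum_xb_x=0$, then $\mu_{L,H}(e^\xi)\le\bE_L[e^\xi]$. This is Gaussian domination, which holds for any single-site potential \cite{FSS,Bis}.
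\item Let $\theta,\chi\in(0,1)$ and let $B$ have side $n$. Under $\bP_L$, the number of sites in the concentric square of side $\theta n$ at which $\zeta^B\le-2\sqrt g\,\chi\log n$ is $n^{2(1-\chi^2)+o(1)}$, in probability as $n\to\infty$ \cite{Dav}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:gff}]
Let $v_\gamma=2/\gamma+g\gamma/2$. As $\gamma<\sqrt{8\pi}=2/\sqrt g$, we have $v_\gamma>2\sqrt g$. Fix $v$ and $\eta\in(0,1/8)$ such that
\begin{equation}\label{eq:v}
2\sqrt g<(1-7\eta)v,\qquad(1+6\eta)v<v_\gamma .
\end{equation}
Take $K$ from (F2), and let $r$ be the power of two with $v\log r\le t<v\log2r$. For an $r$-cube $Q$ with center $z_Q$, let $Q^*$ and $Q^\circ$ be the concentric squares of sides $Kr$ and $r/K$. Set $h_Q=\phi^Q(z_Q)$.

\smallskip\noindent\emph{Step 1: regular cubes.}
Call $Q$ \emph{regular} if $\zeta^{Q^*}\ge-(1-7\eta)t$ on $Q$, and if
\[
|h_{Q'}-\phi^{Q^*}(z_{Q'})|\le\eta t
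\]
for each of the nine $r$-cubes $Q'$ that meet $Q$. The difference in this display is the harmonic average of $\zeta^{Q^*}$ over the boundary of $Q'$. Its variance under $\bP_L$ is the difference of the variances of $\zeta^{Q^*}$ and $\zeta^{Q'}$ at $z_{Q'}$, which is bounded by (F1).

Let $Q_1,\dots,Q_k$ be such that the squares $Q_i^*$ have disjoint interiors. Let $\xi_i$ be a linear functional of $\zeta^{Q_i^*}$ with variance at most $s_i^2$ under $\bP_L$, and let $y_i>0$. Applying (F3) and (F1) to $\sum_iy_i\xi_i/s_i^2$, we get
\begin{equation}\label{eq:dom}
\mu(\xi_i\ge y_i\text{ for all }i)\le\prod_ie^{-y_i^2/2s_i^2}.
\end{equation}
We sum over the condition that fails in each cube. By \eqref{eq:v}, the probability that $Q_1,\dots,Q_k$ are all irregular is at most
\begin{equation}\label{eq:irr}
\Big((r+1)^2\exp\Big(-\frac{(1-7\eta)^2t^2}{2g\log r+C}\Big)+18e^{-ct^2}\Big)^k\le r^{-ck}
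\end{equation}
for large $t$.

Label $Q$ with $-$ if it is regular and $h_Q<(1-4\eta)t$, with $+$ if it is regular and $h_Q>(1+4\eta)t$, and call it bad otherwise. Since $\phi\ge0$, we may apply (F2) to $\phi^{Q^*}$. This gives three implications.
\begin{itemize}
\item If $Q$ is $-$, then $\phi^{Q^*}\le(1-2\eta)t$ on all cubes that meet $Q$. Hence none of them is $+$.
\item If $Q$ is $+$, then $\phi^{Q^*}\ge(1+3\eta/2)t$ on $Q$.
\item If $Q$ is bad and regular, then $\phi^{Q^*}\ge(1-6\eta)t$ on $Q$. Hence $\phi\ge\eta t>a$ on $Q$.
\end{itemize}
In the last case the following event $E$ occurs in $Q$: there is no contact, and $h_Q\le(1+4\eta)t$.

\smallskip\noindent\emph{Step 2: the cost of $E$.}
On $E$ we have $\phi^Q\le(1+6\eta)t$ on $Q^\circ$, again by (F2). Therefore
\[
\sum_{x\in Q^\circ}W(\phi_x)\ge c\,r^{-\gamma(1+6\eta)v}\,\Sigma_Q,\qquad \Sigma_Q=\sum_{x\in Q^\circ}e^{-\gamma\zeta^Q_x}.
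\]
The variables $\Sigma_Q$ depend on the gradients only, and they are i.i.d.\ under $\bP_L$. By \eqref{eq:omega} and \eqref{eq:compare},
\[
\limsup_L\z_r(E)\le e^{r^2\omega}\,\bE_L\Big[\exp\big(-c\,r^{-\gamma(1+6\eta)v}\,\Sigma_Q\big)\Big].
\]
Apply (F4) with $\chi=\gamma\sqrt g/2<1$. There are $r^{2-g\gamma^2/2+o(1)}$ sites of $Q^\circ$ at which $e^{-\gamma\zeta^Q}\ge r^{g\gamma^2}$. Thus $\Sigma_Q\ge r^{\gamma v_\gamma-o(1)}$ in probability.

Now $\log\Sigma_Q$ is a $\gamma$-Lipschitz function of $\zeta^Q$ in the supremum norm, and all variances are $O(\log r)$. By Gaussian concentration, for each $\delta>0$ there is $c(\delta)>0$ such that $\bP_L(\Sigma_Q\le r^{\gamma v_\gamma-\delta})\le r^{-c(\delta)}$ for large $r$. By \eqref{eq:v} we can choose $0<\delta<\gamma v_\gamma-\gamma(1+6\eta)v$. If $\omega\le e^{-2t/v}$, then $r^2\omega\le1$, and we conclude that $\limsup_L\z_r(E)\le r^{-c}$ for large $t$.

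\smallskip\noindent\emph{Step 3: conclusion.}
Among $k$ bad cubes, either $k/2$ satisfy $E$, or at least $k/(8K^2)$ are irregular and have squares $Q^*$ with disjoint interiors. Summing over subsets and using \eqref{eq:chess} and \eqref{eq:irr}, we see that $k$ given cubes are all bad with probability at most $r^{-ck}$, for large $t$ and $L$.

Let $x\in Q$ and $y\in Q'$. By \eqref{eq:dom}, outside an event of probability $r^{-c}$ we have $|\zeta_x^{Q^*}|\le\eta t$ and $|\zeta_y^{(Q')^*}|\le\eta t$. By the first two implications in Step 1, $\phi_x\le t+1$ then forces $Q$ not to be $+$, and $\phi_y\ge t$ forces $Q'$ not to be $-$. Lemma \ref{lem:peierls} bounds the probability in \eqref{eq:forb} by $Cr^{-c}$. This is less than $e^{-\sqrt t}$ for large $t$.
\end{proof}

\begin{corollary}\label{cor:forb}
Assume (A) or (B). There exists $t_0$, and for each $T\ge t_0$ there exists $\lambda(T)>0$, with the following property. If $0\le\lambda\le\lambda(T)$ and $H$ is large enough, then every $t\in[t_0,T]$ is forbidden, for all $\e\ge0$.
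\end{corollary}

\begin{proof}
We can make $\omega$ as small as we like by taking $\lambda$ small and then $H$ large. Under (B), apply Proposition \ref{prop:gff}. Under (A), apply Proposition \ref{prop:main} with $\Delta=\frac12\min(1,\inf_{[0,2t]}W)$, which is at least $ct^{-p}$. By \eqref{eq:omega}, its hypotheses hold as soon as $\omega\le\Delta$.
\end{proof}

\section{The phase diagram}\label{sec:phase}

\subsection{A gap in the contact density}
We write $\overline{\lim}$ for $\limsup_{H\to\infty}\limsup_{L\to\infty}$. In this subsection, forbidden means forbidden for all large $H$. Let $\varrho=L^{-d}\sum_x\mathbf 1(\phi_x\le a)$. The Laplace transform of $L^d\varrho$ is a ratio of partition functions at different values of $\e$. So the exponential Chebyshev inequality gives, for every $\delta>0$,
\begin{equation}\label{eq:conc}
\overline{\lim}\ \mu(\varrho>\partial^+_\e f+\delta)=0,\qquad \overline{\lim}\ \mu(\varrho<\partial^-_\e f-\delta)=0,
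\end{equation}
the second statement being for $\e>0$. We draw three consequences of \eqref{eq:forb}.

First, averaging \eqref{eq:forb} over $x$ bounds the expectation of $\varrho\,\mathbf 1(\phi_0\ge t)$. Hence, for forbidden $t$,
\begin{equation}\label{eq:up}
\partial_\e^-f\cdot\overline{\lim}\ \mu(\phi_0\ge t)\le e^{-\sqrt t}.
\end{equation}

Second, given that the $2d$ neighbors of the origin have height less than $t$, the origin is a contact with conditional probability at least some $q(t)>0$. This bound does not depend on $\e,\lambda,L,H$. We apply \eqref{eq:forb} to the origin and each of its neighbors, and use \eqref{eq:conc}. For forbidden $t$ this gives
\begin{equation}\label{eq:down}
\overline{\lim}\ \mu(\phi_0<t)\le\frac{\partial^+_\e f}{q(t)}+2d\,e^{-\sqrt t}.
\end{equation}

Third, take $x=y$ in \eqref{eq:forb}. If all levels in $[t,T]$ are forbidden, then
\begin{equation}\label{eq:mid}
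\overline{\lim}\ \mu(t\le\phi_0\le T)\le R(t):=\sum_{k\ge0}e^{-\sqrt{t+k}}.
\end{equation}

Increase the level $t_0$ of Corollary \ref{cor:forb} so that $R(t_0)+2de^{-\sqrt{t_0}}\le1/4$, and set $\rho_0=q(t_0)/2$.

\begin{lemma}\label{lem:gap}
Suppose that all levels in $[t_0,T]$ are forbidden, and that $f(\cdot,\lambda)$ is differentiable at $\e>0$, with derivative $\rho$. Then $\rho\le4e^{-\sqrt T}$ or $\rho\ge\rho_0$.
\end{lemma}

\begin{proof}
If $\rho>4e^{-\sqrt T}$, then $\overline{\lim}\,\mu(\phi_0\ge T)\le1/4$ by \eqref{eq:up}. Adding this to \eqref{eq:down} and \eqref{eq:mid}, both with $t=t_0$, we get $1\le\rho/q(t_0)+1/2$.
\end{proof}

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}
Fix $T\ge t_0$ with $4e^{-\sqrt T}\le\rho_0/4$, and let $\lambda_0\le\lambda(T)$. For $\lambda\le\lambda_0$, Lemma \ref{lem:gap} shows that the derivative of $f(\cdot,\lambda)$ takes no value in $(\rho_0/4,\rho_0)$. We check that it takes values on both sides of this gap.

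Let $\e_0=\min_{[0,a]}W>0$. For $\e\le\e_0$ and $\lambda=0$ we have $U\ge0$, so $f(\e,0)=0$. By continuity we can decrease $\lambda_0$ so that the mean slope of $f(\cdot,\lambda)$ on $[\e_0/2,\e_0]$ is less than $\rho_0$ for all $\lambda\le\lambda_0$. On the other hand $f(\e,\lambda)\ge\e-C$ and $f(0,\lambda)\le C$. So the mean slope on $[0,4C]$ is at least $1/2\ge\rho_0$.

By convexity there is a unique $\e_*(\lambda)\in[\e_0/2,4C]$ at which the derivative passes from at most $\rho_0/4$ to at least $\rho_0$. It is the unique maximizer of $\e\mapsto\rho_0\e/2-f(\e,\lambda)$. Since $f$ is jointly continuous, $\e_*$ is continuous. For any larger $T$ and $\lambda\le\lambda(T)$, Lemma \ref{lem:gap} improves the bound on the left derivative to $4e^{-\sqrt T}$. This proves Theorem \ref{th2}, with $\e_w:=\e_*(0)$.

For $\lambda=0$ the level $T$ is arbitrary, so the derivative vanishes on $(0,\e_w)$. This gives Theorem \ref{th1} i). If $\e<\e_w$, then \eqref{eq:down} shows that $\nu(\phi_0<t)\le2de^{-\sqrt t}$ for all $t\ge t_0$. Letting $t\to\infty$ proves ii). If $\e>\e_w$, then $\partial_\e^-f\ge\rho_0$, and the bounds in iii) follow from \eqref{eq:conc} and \eqref{eq:up}. They are uniform in $\e$ and give tightness. Any limit point as $\e\downarrow\e_w$ is therefore a Gibbs measure at $\e_w$ with the same bounds.
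\qed

\subsection{Proof of Theorem \ref{th3}}\label{sec:th3}
Let $U_0=W+\lambda P$. We claim that, as $\lambda\to0$,
\begin{equation}\label{eq:U1}
\inf U_0=u+o(\ell^{-p}),\qquad \sup_{|h-\ell|\le\sqrt\ell}U_0(h)=u+o(\ell^{-p}).
\end{equation}
We also claim that for each $\eta\in(0,1)$ there is $c_\eta>0$ such that, for small $\lambda$,
\begin{equation}\label{eq:U2}
U_0(h)\ge u+c_\eta(1+h\wedge\ell)^{-p}\qquad\text{if }|h/\ell-1|\ge\eta .
\end{equation}
To see this, put $\psi(x)=x^{-p}+px^\sigma/\sigma$. This function decreases strictly on $(0,1]$ and increases strictly on $[1,\infty)$, and $u=A\psi(1)\ell^{-p}$. Locally uniformly in $x\in(0,\infty)$ we have $\ell^pU_0(x\ell)\to A\psi(x)$. For large $x$ we use the bound $\ell^pU_0(x\ell)\ge Apx^\sigma/\sigma$, whose limit as $x\to\infty$ exceeds $A\psi(1)$. Finally, $W(h)\ge c(1+h)^{-p}$ for all $h$. If $\delta$ is small and $h\le\delta\ell$, then $|\lambda P(h)|+|u|\le\frac c2(1+h)^{-p}$. These three observations give \eqref{eq:U1} and \eqref{eq:U2}.

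By \eqref{eq:fbounds} and \eqref{eq:U1}, uniformly in $\e\ge0$ and $H\ge2\ell$,
\begin{equation}\label{eq:flow}
f_H\ge-u-o(\ell^{-p}).
\end{equation}
Fix $\eta\in(0,1)$, and use \eqref{eq:U2} with $\eta/2$ in place of $\eta$. For small $\lambda$ and $H\ge2\ell$, Proposition \ref{prop:main} then applies, with $\Delta=c'_\eta(t\wedge\ell)^{-p}$, to every $t$ that exceeds a constant $t_\eta$ and satisfies $|t/\ell-1|\ge\eta$. Corollary \ref{cor:forb} covers the levels in $[t_0,t_\eta]$. So for small $\lambda$ and large $H$,
\begin{equation}\label{eq:all}
\text{every $t\in[t_0,(1-\eta)\ell]$ is forbidden.}
\end{equation}
The last part of Proposition \ref{prop:main} also gives
\begin{equation}\label{eq:top}
\limsup_L\mu_{L,H}(\phi_0\ge t)\le e^{-\sqrt t}\qquad\text{for all }t\ge(1+\eta)\ell,\ H\ge2\ell .
\end{equation}

\smallskip\noindent\emph{Proof of i).}
Let $\e>\e_*(\lambda)$ and $\eta=1/2$. By \eqref{eq:up} and \eqref{eq:all}, $\overline{\lim}\,\mu(\phi_0\ge t)\le e^{-\sqrt t}/\rho_0$ for $t\in[t_0,\ell/2]$. For $t\in[\ell/2,3\ell/2]$ we use this bound at the level $\ell/2\ge t/3$. For larger $t$ we use \eqref{eq:top}.

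\smallskip\noindent\emph{Proof of ii).}
Let $\e<\e_*(\lambda)$. Lemma \ref{lem:gap} with $T=\ell/2$ gives $\partial_\e^+f\le4e^{-\sqrt{\ell/2}}$. Since $\e_*$ is bounded, \eqref{eq:fbounds} and \eqref{eq:U1} imply
\[
f(\e,\lambda)\le f(0,\lambda)+Ce^{-\sqrt{\ell/2}}\le-u+o(\ell^{-p}).
\]
Together with \eqref{eq:flow}, this proves the claim on $f$. Next, fix $\eta$ and $t\ge t_0$. By \eqref{eq:down}, \eqref{eq:mid}, \eqref{eq:all} and \eqref{eq:top}, for small $\lambda$,
\[
\nu(|\phi_0/\ell-1|>\eta)\le\frac{4e^{-\sqrt{\ell/2}}}{q(t)}+2de^{-\sqrt t}+R(t)+e^{-\sqrt\ell}.
\]
Let $\lambda\to0$ and then $t\to\infty$.

\smallskip\noindent\emph{Proof of iii).}
Take limit points of measures in $\cM(\e,\lambda)$ as $\e\downarrow\e_*(\lambda)$ and as $\e\uparrow\e_*(\lambda)$. They are supported on finite heights by \eqref{eq:top}, so they are Gibbs measures. They inherit the bounds in i) and ii), and are therefore distinct for small $\lambda$.

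\smallskip\noindent\emph{Proof of iv).}
Let $\sigma>0$ and $\e>\e_*(\lambda)$. By the bounds in the proof of i), of which \eqref{eq:top} is uniform in $H$, we have $\overline{\lim}\,\mu(P(\phi_0))\le C_1$ for a constant $C_1$. Let $(\rho,m)$ be a limit point of $(\mu(\phi_0\le a),\mu(P(\phi_0)))$. Then $(\rho,m)\in[\rho_0,1]\times[0,C_1]$, and Jensen's inequality gives
\begin{equation}\label{eq:tangent}
f(\e',\lambda')\ge f(\e,\lambda)+\rho(\e'-\e)-m(\lambda'-\lambda)\qquad\text{for all }\e',\lambda'.
\end{equation}
Letting $\e\downarrow\e_*(\lambda)$, we obtain a pair $(\rho_\lambda,m_\lambda)$ in the same rectangle for which \eqref{eq:tangent} holds at the point $(\e_*(\lambda),\lambda)$.

Let $\mathcal K$ be the set of pairs in the rectangle for which \eqref{eq:tangent} holds at the point $(\e_w,0)$. It is compact. By continuity of $f$ and $\e_*$, it contains all limit points of $(\rho_\lambda,m_\lambda)$ as $\lambda\to0$. Define $\rho_*$ as the smallest first coordinate of a point of $\mathcal K$. Then $\liminf_{\lambda\to0}\rho_\lambda\ge\rho_*$.

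Put $D=\e_w-\e_*(\lambda)$ and $F=f(\e_*(\lambda),\lambda)$. By ii) and continuity, $F=-u(1+o(1))$. We apply \eqref{eq:tangent} at each of the two points, evaluated at the other. Since $f(\e_w,0)=0$, this gives
\[
F\ge-\rho_*D-C_1\lambda,\qquad 0\ge F+\rho_\lambda D .
\]
As $\sigma>0$, we have $u>0$ and $\lambda=o(u)$. The first inequality gives $D\ge(1-o(1))u/\rho_*$, and the second gives $D\le(1+o(1))u/\rho_*$.
\qed

\appendix
\section{The free surface}

Here we prove Lemma \ref{lem:free}. The only property of the interaction that requires a case distinction is the following.

\begin{lemma}\label{lem:G}
There exist $c_0,C_0>0$ such that, for all $L$ and all real numbers $(j_e)$ with $|j_e|\le c_0$,
\[
\bE_L\exp\Big(\sum_ej_e\nabla_e\phi\Big)\le\exp\Big(C_0\sum_ej_e^2\Big).
\]
\end{lemma}

\begin{proof}
In case 1) of Definition \ref{def:V}, the variable $\sum_ej_e\nabla_e\phi$ is centered. By the Brascamp--Lieb inequality \cite{BL}, its variance under any linear tilt of $\bP_L$ is at most $\sum_ej_e^2/\inf V''$. Integrating twice gives the claim.

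In case 3), the gradient configurations form a lattice $\Gamma$. By Poisson summation, $\sum_{v\in\Gamma}e^{-\beta|v-b|^2}\le\sum_{v\in\Gamma}e^{-\beta|v|^2}$ for every vector $b$. The choice $b=j/2\beta$ gives the claim with $C_0=1/4\beta$.

In case 2) we use a complex translation, as in \cite{MS}. The gradient configurations form a closed subgroup $\Gamma$ of the group of $\bbS$-valued functions on the edges. Let $\hat w$ be the Fourier transform of $e^{-\beta|h|}$ on $\bbS$, that is,
\[
\hat w(\theta)=\frac{2\beta}{\beta^2+\theta^2}\quad\text{if }\bbS=\bbR,\qquad \hat w(\theta)=\frac{\sinh\beta}{\cosh\beta-\cos\theta}\quad\text{if }\bbS=\bbZ .
\]
By Poisson's formula, the integral of $\prod_ee^{-\beta|v_e|+j_ev_e}$ over $\Gamma$ is a fixed multiple of the integral of $\prod_e\hat w(\theta_e-ij_e)$ over the annihilator of $\Gamma$. Taking real parts, we find
\begin{align*}
|\beta^2+(\theta-ij)^2|&\ge(\beta^2+\theta^2)\Big(1-\frac{j^2}{\beta^2}\Big),\\
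|\cosh\beta-\cos(\theta-ij)|&\ge(\cosh\beta-\cos\theta)\Big(1-\frac{\cosh j-1}{\cosh\beta-1}\Big).
\end{align*}
Hence $|\hat w(\theta-ij)|\le e^{C_0j^2}\hat w(\theta)$ for $|j|\le\beta/2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:free}]
(a) Since $d\ge2$, the effective resistance between two sites of a cube of side $r$ is at most $C\log2r$. Choose two distinct sites $x_Q,y_Q$ in each $r$-cube $Q$, and let $\theta^Q$ be the unit current flow between them inside $Q$. Then
\[
\phi_{x_Q}-\phi_{y_Q}=\sum_e\theta^Q_e\,\nabla_e\phi,\qquad|\theta_e^Q|\le1,\qquad\sum_e(\theta^Q_e)^2\le C\log2r .
\]
Each edge belongs to at most $2^d$ cubes, so Lemma \ref{lem:G} applies to $j=2^{-d}c_0\sum_Q\theta^Q$. By Markov's inequality, the probability that $\phi_{x_Q}-\phi_{y_Q}>s$ for all $Q$ is at most $((2r)^Ce^{-cs})^{(L/r)^d}$. Summing over the at most $(r+1)^{2d}$ choices in each cube proves (a). The same argument with a single flow gives
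\begin{equation}\label{eq:osc}
\bP_L(\osc_{\bbT_L}\phi>s)\le(2L)^Ce^{-cs}.
\end{equation}

(b) On a rectangular torus with one side equal to $n$, the partition function is $\operatorname{Tr}\mathsf T^n$ for a symmetric Hilbert--Schmidt transfer operator $\mathsf T$. For even $n$ we have $\operatorname{Tr}\mathsf T^{2n}\le(\operatorname{Tr}\mathsf T^n)^2$. Using this in each direction gives $Z_{2L,H}\le Z_{L,H}^{2^d}$. Thus $L^{-d}\log Z_{L,H}$ is nonincreasing in $L$, and it is bounded below because the heights are bounded. Its limit is nondecreasing in $H$.

Write $Z^0_{L,H}$ for the partition function with $U\equiv0$, and let $\kappa_H=\lim_LL^{-d}\log Z^0_{L,H}$. By the monotonicity in $L$,
\begin{equation}\label{eq:kup}
\kappa_H\le L^{-d}\log Z^0_{L,H}\le L^{-d}\log\big((H+1)Z_L^{\rm free}\big).
\end{equation}
Conversely, by \eqref{eq:osc} there is a constant $C_2$ such that, if $H\ge C_2\log L$, the oscillation is at most $H/2-1$ with $\bP_L$-probability at least $1/2$. Adding any constant in $[\lfloor H/2\rfloor,\lfloor H/2\rfloor+1)$ places such a configuration in $[0,H]$. Hence $Z^0_{L,H}\ge\frac12Z_L^{\rm free}$.

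Now tile a larger torus with disjoint boxes of $L^d$ sites. Removing the periodic edges of a box increases its weight, since $V\ge0$. Each edge between two boxes costs at most $CH^2$. Therefore
\begin{equation}\label{eq:klow}
\kappa_H\ge L^{-d}\log Z_L^{\rm free}-CH^2/L\qquad\text{if }H\ge C_2\log L .
\end{equation}
For large $H$, let $L$ be the largest power of two allowed in \eqref{eq:klow}, and use \eqref{eq:kup} with $2H$ in place of $H$. This gives $\kappa_{2H}\le\kappa_H+Ce^{-cH}$. It follows that $\kappa=\lim_H\kappa_H$ is finite, and that
\begin{equation}\label{eq:slit}
0\le\kappa-\kappa_H\le Ce^{-cH}\qquad\text{for all }H\ge1 .
\end{equation}
Taking $H=\lceil C_2\log L\rceil$ in \eqref{eq:klow} gives $\limsup_LL^{-d}\log Z_L^{\rm free}\le\kappa$. The bound $Z_{L,H}\ge e^{L^d(\kappa+f_H)}$ is the monotonicity in $L$. Finiteness of $f$ follows from (c).

(c) The upper bound follows from $\kappa_H\le\kappa$. For the lower bound, restrict all heights to $[h,h+w]$ and use \eqref{eq:slit} with $w$ in place of $H$.
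\end{proof}

\end{document}
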